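# Level lines of planar Eulerian orientations and critical Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the level lines of the six-vertex model on random planar maps, that is, of quartic Eulerian orientations with a weight $\omega$ per alternating vertex. For every $\omega\in[0,2)$, the nested level lines of a critical Boltzmann map with a long boundary converge to those of a Gaussian free field on an independent critical Liouville quantum gravity disk. The convergence holds jointly for their lengths, relative positions, heights and enclosed volumes. One unit of discrete height corresponds to an increment $\arccos(-\omega/2)$ of the field.

The proof has a discrete part and a continuous part. We give a bijection that encodes discrete level lines by random walk excursions, which converge to excursions of Cauchy processes with drift. We then show that the same excursions encode the level lines of the free field on the critical disk.

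## 1. Introduction

Planar maps carrying a model of statistical mechanics have been counted for decades, using recursive decompositions, matrix integrals and bijections. Behind much of this work lies a prediction from physics: a large decorated map should resemble a Liouville quantum gravity (LQG) surface carrying an independent, conformally invariant object.

We prove a form of this prediction for the *six-vertex model*: quartic maps with an Eulerian orientation, weighted by $\omega$ at each vertex where incoming and outgoing edges alternate. Dually, these are quadrangulations with integer labels that change by $\pm1$ along edges. The case $\omega=1$ is the uniform model, and $\omega=0$ corresponds bijectively to Eulerian orientations of general maps.

Kostov [Ko] and Zinn-Justin [ZJ] predicted that, for $\omega\le2$, the model describes a free boson coupled to gravity. In probabilistic terms this is a Gaussian free field (GFF) on critical ($\gamma=2$) LQG. The generating functions were found by Bousquet-Mélou and Elvey Price [BE1, BE2] and by Elvey Price and Zinn-Justin [EZ], and bijections followed [Bu, ADS]. The last section of [BE2] asks for the limiting behaviour of the map and its labels. It singles out the volume of a Boltzmann map with a boundary and the length of a level line.

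Much is known for neighbouring models.

- On the square lattice, the six-vertex height function converges to the GFF [DKLM, OA2].
- Perimeters and volumes in loop-$O(n)$ maps were studied in [CCM, ADH, Ka]. They match those of conformal loop ensembles (CLE) on LQG [MSW, AG2].
- The value $\omega=2$ is the Fortuin–Kasteleyn model with $q=4$. Its encoding walk was treated in [DHPW], and conformal and metric convergence is the subject of the preprint [OA1].

At $\gamma=2$, these results on maps concern $\mathrm{CLE}_4$, which has no free parameter. For $\omega<2$ the variance of the field depends on $\omega$, and we know of no earlier result identifying the limit.

Let us state our results. Throughout, $\omega\in[0,2)$ and
$$\varphi=\arccos\Big(-\frac\omega2\Big),\qquad \beta=1-\frac\varphi\pi,\qquad x_c=\frac1{2+\omega},\qquad t_c=\frac{x_c^2\sin\varphi}{2\pi\beta}.$$

**The discrete side.** A *patch* of size $\ell$ and level $k$ is a labelled quadrangulation with a boundary of length $2\ell$, along which the labels alternate between $k$ and $k+1$. A *Boltzmann patch* has weight $t_c$ per vertex and $\omega$ per face with only two labels.

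The level lines that reach the boundary cut a patch into pieces of two kinds. Some are patches. The others are *pockets*, in which all edges leaving the boundary go upward, or all go downward. We give a patch of level $k$ the *height* $k\varphi$, and an upward or downward pocket of level $k$ the height $k\varphi+\pi$ or $k\varphi-\pi$.

Each piece is cut in turn (see Section 3), and its children are numbered by decreasing size. Starting from a Boltzmann patch of size $\ell$ and level $0$, we obtain pieces indexed by words $u$ on the positive integers. Piece $u$ has a size $L^\ell_u$, a number of vertices $V^\ell_u$, a height $H^\ell_u$, and a *coding path* $\mathbf e^\ell_u$ on $[0,1]$. The jumps of this path record the relative sizes of the children and their positions along the boundary.

**The continuous side.** Let $h$ be a zero-boundary GFF with covariance $\sim-\log|z-w|$. For $a\in(0,\pi)$, the *arc loop ensemble* $\mathbb A_a(h)$ of [ASW] is a union of level lines. It cuts the domain into *cells*, on whose boundary $h$ equals $a$ or $a-\pi$.

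Suppose that the domain is a rooted critical LQG disk independent of $h$. Parametrise its boundary counterclockwise by $[0,1]$, proportionally to quantum length. The *coding path* of $\mathbb A_a(h)$ jumps up at the first boundary point of each cell of value $a-\pi$, and down at the last boundary point of each cell of value $a$. The size of the jump is the relative perimeter of the cell, and the cell is rooted at that point.

We start from a disk of perimeter $1$, regarded as a patch of level $0$, and cut repeatedly as in the following table. In each cell, $h$ stands for the field minus its boundary value. The discrete pieces follow the same table.

| Parent, of level $k$ | Cut along | Negative jumps | Positive jumps | Level of children |
|---|---|---|---|---|
| patch | $\mathbb A_\varphi(h)$ | patches | downward pockets | $k+1$ |
| upward pocket | $\mathbb A_{2\varphi-\pi}(h)$ | patches | downward pockets | $k+2$ |
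| downward pocket | $\mathbb A_{2\varphi-\pi}(-h)$ | patches | upward pockets | $k-2$ |

For $\omega=0$, we agree that $\mathbb A_0$ has a single cell and coding path $s\mapsto s\mathbf 1_{s<1}$. Cell $u$ has a coding path $\mathbf e_u$, a quantum perimeter $L_u$ and a quantum area $A_u$. We write $H_u$ for the value of the original field on its boundary.

**Theorem 1.1.** *Let $\omega\in[0,2)$. Boltzmann patches are well defined, and as $\ell\to\infty$,*
$$\Big(\mathbf e^\ell_u,\ \frac{L^\ell_u}{\ell},\ \frac{4\beta\log\ell}{\ell^2}\,V^\ell_u,\ H^\ell_u\Big)_u\ \longrightarrow\ \big(\mathbf e_u,\ L_u,\ A_u,\ H_u\big)_u$$
*in law, for the product topology and the Skorokhod topology on paths.*

The labels thus behave like $h/\varphi$. On the square lattice, the role of $\varphi=\frac\pi2+\arcsin\frac\omega2$ is played by $(2\pi\arcsin\frac\omega2)^{1/2}$ [OA2]. The two constants agree only at $\omega=2$.

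The empty word already deals with the two observables mentioned above.

- The number of quadrangles, multiplied by $4\beta\log\ell/\ell^2$, converges to the inverse of a standard exponential variable.
- The rescaled length of the level line from a uniform boundary point to the root converges to the quantum length of an $\mathrm{SLE}_4(-2\beta;2\beta-2)$.

Our second result describes the limit. Let $X^a$ be the Cauchy process with drift given by
$$\mathbb E\,e^{i\theta X^a_s}=e^{s(i\theta\cos a-|\theta|\sin a)}.$$
Let $\mathsf E_a$ be the law of its bridge from $0$ to $0$ on $[0,1]$, shifted cyclically so as to start at its minimum. Such a path is almost surely determined by its jumps.

**Theorem 1.2.** *Let $a\in(0,\pi)$. On a critical LQG disk independent of $h$, the coding path of $\mathbb A_a(h)$ exists and has law $\mathsf E_a$. Given this path, the rooted cells are independent critical LQG disks with the prescribed perimeters.*

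The discrete counterpart is a bijection. Define the *step* of a piece of size $j$ to be $j-1$ for a pocket and $-j-1$ for a patch. Call a sequence of pieces an *excursion* if its steps sum to $-1$ and all earlier partial sums are non-negative.

**Theorem 1.3.** *There is a weight-preserving bijection between patches of size $\ell$ and excursions of $\ell+1$ patches and downward pockets.*

**Outline of the paper.** Section 2 collects definitions and known results. Section 3 constructs the bijection and its analogue for pockets. Section 4 analyses the generating function of [BE2] near $t_c$. Theorem 1.2 is proved in Section 5 and Theorem 1.1 in Section 6. Section 7 lists what remains open. The appendix proves the conformal welding identity used in Section 5.

## 2. Preliminaries

### 2.1. Patches and pockets

A *labelled map* is a planar map with an outer face, whose inner faces are quadrangles and whose vertices carry integers differing by $\pm1$ along edges. An inner face is *bicoloured* if it shows only two labels.

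**Definition 2.1.** A *patch* of level $k$ and size $\ell\ge0$ is a labelled map whose outer face has degree $2\ell$ and labels alternating between $k$ and $k+1$. For $\ell=0$ it is a single vertex.

A *downward pocket* is such a map with three further properties: its boundary is a simple cycle, it has an inner edge, and every inner edge touching the boundary joins a boundary vertex labelled $k$ to a vertex labelled $k-1$. In an *upward pocket* these edges go from $k+1$ to $k+2$.

All of these are rooted at an outer corner labelled $k$. When a construction requires the other label, we move the root one step counterclockwise.

The *volume* $V$ counts all vertices of a patch, but only the inner vertices of a pocket. The weight of a piece is $t^V\omega^{\#\text{bicoloured faces}}$. Let $p_\ell$ and $d_\ell$ be the total weights of patches and of downward pockets of size $\ell$, at a fixed level. Reversing the labels shows that $d_\ell$ also counts upward pockets. Put
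$$\mathcal M(x)=\mathcal M_t(x)=\sum_{\ell\ge0}p_\ell\,x^{-\ell-1}+\sum_{\ell\ge1}d_\ell\,x^{\ell-1}.\tag{1}$$

This is the series $\mathcal M$ of [BE2, §4] at $v=1$. Indeed, a patch of size $\ell$ has $V-\ell-1$ quadrangles. In a pocket of size $\ell$, exactly $\ell$ inner faces lie along the boundary. Contracting the boundary turns them into digons, and gives bijectively a D-patch of [BE2] with outer degree $2$, with $\ell-1$ inner digons and $V-1$ quadrangles.

### 2.2. Quantum disks

For $\gamma\in(0,2]$, a quantum surface is a domain with a field $\Phi$, considered up to the changes of coordinates $\Phi\mapsto\Phi\circ f+(\frac2\gamma+\frac\gamma2)\log|f'|$. It carries a boundary length measure $\nu$ and an area measure. Neither charges an independent Lebesgue-null set.

We recall the two-pointed disks of [DMS, AHS]. Let $\mathcal S=\mathbb R\times(0,\pi)$, and let $\Phi^\dagger$ be a free-boundary GFF on $\mathcal S$ minus its vertical averages. For $W\ge\gamma^2/2$, put $\mu=W/\gamma-\gamma/2$ and
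$$\widehat\Phi(z)=\Phi^\dagger(z)-\big|B_{2x}+(\mu x,0,0)\big|,\qquad x=\operatorname{Re}z,\tag{2}$$
where $B$ is an independent two-sided Brownian motion in $\mathbb R^3$. By the Rogers–Pitman theorem, the last term is the conditioned Brownian motion of the usual definition. The infinite measure $\mathsf D_W$ is the law of $\widehat\Phi+c$, marked at $\pm\infty$, with $c$ distributed as $e^{-\mu c}dc$. It is invariant under exchanging the two sides or the two ends.

The *chain* built on a measure $N$ is the law of the ordered atoms of a Poisson process of intensity $N$, run for a Lebesgue-distributed time. For $W<\gamma^2/2$, $\mathsf D_W$ is the chain built on $\mathsf D_{\gamma^2-W}$.

For every $W$, the length of one side has law proportional to $x^{-2W/\gamma^2}dx$. We write $\mathsf D_W^x$ for the conditional law given that this length is $x$.

**Proposition 2.2.** *Let $\gamma=2$, let $W_1,W_2\in(0,2]$, and assume $2\le W_1+W_2<4$. Cut a sample of $\mathsf D_{W_1+W_2}$ along an independent $\mathrm{SLE}_{\gamma^2}(W_1-2;W_2-2)$ joining its marked points. The surfaces to the left and right of the curve have joint law proportional to*
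$$\int_0^\infty \mathsf D^x_{W_1}\otimes\mathsf D^x_{W_2}\ x^{-2(W_1+W_2)/\gamma^2}\,dx,\tag{3}$$
*where $x$ is the length of their sides along the curve.*

For $\gamma<2$ this is a theorem of Ang, Holden and Sun [AHS, Thm. 2.2]. We pass to the limit in Appendix A.

Outside the appendix, $\gamma=2$. The *critical disk* of perimeter $L$ is $\mathsf D_2$ conditioned on its perimeter and rooted at one marked point. We use two of its properties.

- Under $\mathsf D_2$, the side lengths have density proportional to $(L+L')^{-2}$. Given them, the surface rooted at either marked point is a critical disk of perimeter $L+L'$.
- The area of the disk of perimeter $L$ is a constant times $L^2/\mathcal E$, with $\mathcal E$ standard exponential. We normalise area so that the constant is $1$.

Both follow from their subcritical versions, [DMS, Prop. A.8] and [AG1, Thm. 1.2], by the convergence of disks in [AHPS, Lemma 4.5].

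### 2.3. Level lines of the free field

Fix $a\in(0,\pi)$ and put $r_-=a/\pi$ and $r_+=1-r_-$. Cells of value $a$ have sign $-$, and cells of value $a-\pi$ have sign $+$. We recall the construction of $\mathbb A_a$ from [ASW, §6] and [AS, §3.2].

Draw the level line from a boundary point $x_1$ to the root $x_0$, with values $a-\pi$ on its left and $a$ on its right. It is an $\mathrm{SLE}_4(2r_--2;2r_+-2)$. The components of its complement are *beads*, of sign $+$ on the left and $-$ on the right. Each is bounded by an *arc* of the boundary and a *chord*.

In a bead of sign $\pm$, the next level line joins the two ends of the chord. It is a conditionally independent $\mathrm{SLE}_4$ with force $0$ on the side of the chord and $2r_\pm-2$ on the side of the arc. The region between this line and the chord is a cell of sign $\pm$. The other components are beads of sign $\mp$, in which one continues.

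Every cell appears after finitely many steps, and the result does not depend on $x_0$ and $x_1$. Since the first beads accumulate at $x_0$, it follows that every boundary interval is touched by a cell. Given the cells and their values, the field in each cell is its value plus an independent zero-boundary GFF.

## 3. A bijection with walks

### 3.1. Collared patches

A patch of level $0$ is *collared* if each outer corner labelled $1$ lies at a vertex of degree $2$ whose other corner is inner. Such vertices are called *tips*. A *unit* is a path labelled $0,1,0$ along the contour of a face.

The *flat quadrangle* is the $4$-cycle labelled $0,1,0,1$. In this subsection only, we count it as a downward pocket of size $2$.

**Proposition 3.1.** *Collared patches with $n$ tips are in bijection with excursions of $n+1$ patches and downward pockets of level $0$.*

The proof combines a gasket decomposition, as in [BBG], with a sewing procedure reminiscent of [KMSW].

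*Proof.* **Cutting.** Let $G$ be the connected component of the boundary in the graph formed by the edges labelled $\{0,1\}$. Let $f$ be an inner face of $G$. An edge leaving a corner of $f$ towards its interior goes from $0$ to $-1$, or from $1$ to $2$.

Two consecutive corners of $f$ cannot both contain such edges, since a quadrangle cannot contain both $-1$ and $2$. If two consecutive corners are both empty, the quadrangle between them has three sides in $G$, hence four, and $f$ is flat. Otherwise empty and non-empty corners alternate.

Call $f$ *open* if it is incident to a tip. The corner at the tip is empty, so an open face, cut out along its contour, is a downward pocket.

Delete the tips, their edges, and the interiors of the open faces. The remaining components are patches of level $0$, possibly single vertices. Every unit of an open face is either a tip with its two edges, or an outer unit of one of these patches. All outer units of the patches arise in this way.

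Now contract each patch to a point and regard each tip as an edge. This gives a plane map with $n$ edges, each incident exactly once to the outer face. Such a map is a tree of cycles. Hence the incidence graph of patches and open faces is a tree with $n+1$ nodes, and two neighbours meet along a single path of zero or more units. We root this tree at the patch containing the root.

Walk counterclockwise around the boundary, from the root back to the root. List each open face when it is first met and each patch when it is last met, and root it at that point.

**Sewing.** Conversely, take an excursion with partial sums $S_i$. We build a map step by step. After $i$ steps, its boundary consists of $i$ tips leading from the root to a current vertex, followed by a simple path of $S_i$ units returning to the root. We call this path the *frontier*. We start with a single vertex.

- For a pocket of size $j$, attach its root vertex to the current vertex. Declare its first unit to be a tip and move across it. The other $j-1$ units join the frontier.
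- For a patch of size $j$, sew its contour, read clockwise from its root, to the first $j$ units of the frontier. Declare the next unit of the frontier to be a tip and move across it.

The excursion condition says precisely that these operations are possible, except that the last patch exhausts the frontier and leaves no next unit. The result is a collared patch with $n$ tips.

The vertices of a patch leave the frontier as soon as it is sewn. The patches are therefore disjoint, and cutting recovers the sequence.

Finally, start from a collared patch and consider the moment when one of its patches is met for the last time. Its children in the tree have been passed entirely, and its parent has been listed. Its clockwise contour runs along its children from last to first, then along its parent, whose next unit is a tip. By induction, these are the first units of the frontier. Sewing the list thus rebuilds the map. $\square$

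The $i$th piece is rooted next to the $i$th tip. The frontier is the discrete *level line* from that point to the root, and $S_i$ is its length in units.

### 3.2. Patches: proof of Theorem 1.3

Take a patch of level $-1$ and size $\ell$. Glue a quadrangle labelled $0,-1,0,1$ onto each outer corner labelled $-1$. This gives a collared patch with $\ell$ tips and no flat open face. Deleting the tips reverses the operation.

Apply Proposition 3.1. No bicoloured face has been added, and each original vertex is counted in the volume of exactly one piece. The bijection is therefore weight-preserving. $\square$

By the cycle lemma,
$$p_\ell=\frac1{\ell+1}[x^{-1}]\,\mathcal M(x)^{\ell+1}.\tag{4}$$
This is what Lagrange inversion extracts from the identity $\mathcal M(\mathcal M(x))=x$ of [BE2, Prop. 1.4], here proved bijectively.

### 3.3. Pockets

Take an upward pocket of level $-2$ and size $\ell$, and contract its boundary to a vertex $v_0$ labelled $-1$. Around $v_0$ there are $\ell$ digons and some number $n$ of corners of quadrangles.

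Slit every edge at $v_0$ lengthwise, keeping its other endpoint intact, and discard the digons. Give each of the $n$ corners its own copy of $v_0$, and relabel these copies $1$. We obtain a collared patch with $n$ tips, rooted at the place of the root digon.

To reverse the operation, we only need to know how the $n$ corners and the $\ell-1$ other digons were interleaved. Every collared patch and every interleaving can occur.

Let us follow the weights. A quadrangle at $v_0$ becomes one of three things:

- a flat open face with one tip, if it was not bicoloured;
- a flat open face with two tips, if it contained $v_0$ twice;
- a non-bicoloured face with one tip in a non-flat pocket, otherwise.

So the number of bicoloured faces at $v_0$ was $n$ minus the number of flat pieces. This equals the number of non-flat pieces minus one. Consequently
$$d_\ell=\sum_{n\ge0}\binom{n+\ell-1}{n}c_n,\qquad c_n=\frac{[x^{-1}]\,(x+\omega\mathcal M(x))^{n+1}}{\omega\,(n+1)}.\tag{5}$$
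For $\omega=0$, the excursion consists of $n$ flat pieces followed by a patch, and $c_n=p_n$.

Downward pockets are treated by reversing the labels. The *children* of a piece are the non-flat terms of its excursion, and their volumes add up to its volume. A piece of size $\ell\ge1$ whose excursion has $n+1$ steps has the *coding path*
$$s\mapsto S_{\lfloor (n+1)s\rfloor}/\ell,\qquad 0\le s\le1.$$

In a Boltzmann pocket the interleaving is uniform given $n$. Positions measured in tips therefore agree asymptotically with positions along its boundary. Ties in size are broken by position, and missing pieces are given trivial data.

## 4. The generating function near criticality

**Proposition 4.1.** *The series $\mathcal M_t(x)$ converges for $0\le t\le t_c$ and $|x|=x_c$, and $\mathcal M_{t_c}(x_c)=x_c$. Fix $m\ge0$ and put $t_\ell=t_c\exp(-\beta m^2\log\ell/\ell^2)$. For real $\theta$, as $\ell\to\infty$,*
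$$\ell\Big(\frac{\mathcal M_{t_\ell}(x_ce^{i\theta/\ell})}{x_c}-1\Big)\longrightarrow i\theta\cos\varphi-\sqrt{\theta^2+m^2}\,\sin\varphi.\tag{6}$$

The value $t_c$ is the one predicted in [BE2, §6.4].

### 4.1. The parametrisation

For small $t>0$, the series $\mathcal M$ is parametrised in [BE2, §6 and App. B] by a function $\chi$. It is $x_c$ minus a multiple of the theta quotient $(\vartheta(z+\varphi/2)+\vartheta(z-\varphi/2))/\vartheta(z)$, and it vanishes at $z=0$.

Write the nome as $q=e^{-y}$, and put $T=2\pi^2/y$ and $w=Tz/\pi$. Define
$$f(y)=\frac1{2\cosh y+\omega},\quad g(w)=\frac{\sinh\beta w}{\beta\sinh w},\quad F(y)=\sum_{n\in\mathbb Z}f(ny),\quad G(T)=\sum_{n\in\mathbb Z}g(nT).$$
The classical Fourier series of the theta quotient, followed by Poisson summation, gives $yF(y)=\pi\beta\,G(T)/\sin\varphi$ and
$$1-\frac{\chi(w)}{x_c}=\frac1{F(y)}\sum_{n\in\mathbb Z} f(ny)e^{2\pi inw/T}=\frac1{G(T)}\sum_{n\in\mathbb Z} g(w+nT).\tag{7}$$

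In this notation, the result of [BE2] reads $\mathcal M(\chi(w))=\chi(w-i\pi)$ for $0<\operatorname{Im}w\le\pi/2$. Horizontal periods in this strip are sent to clockwise loops around $0$. Thus, for small $t$ and all small $\delta>0$,
$$[x^k]\mathcal M=-\frac1{2\pi i}\int_{i\delta}^{T+i\delta}\chi(w)^{-k-1}\chi(w-i\pi)\chi'(w)\,dw.\tag{8}$$
Taking $k=-1$ and using the Fourier series gives
$$t=\frac{x_c^2}{2}\frac{d}{dy}\frac1{F(y)}=t_c\Big(\frac1{G(T)}+\frac{TG'(T)}{G(T)^2}\Big).\tag{9}$$

**Lemma 4.2.** *Formula (9) defines an increasing analytic diffeomorphism $T\mapsto t$ from $(0,\infty)$ to $(0,t_c)$. Formula (8) holds on this whole range.*

*Proof.* The limits at both ends are immediate from (9). The condition $dt/dT>0$ is equivalent to $2F'^2<FF''$, and also to $2G'^2<GG''$.

By Cauchy–Schwarz, $2F'^2<FF''$ holds at $y$ as soon as
$$0<f'^2\le\tfrac98ff''\ \text{ on }[y,\infty),\qquad \tfrac52\sum_{n\ge1}f(ny)<f(0).$$
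The same criterion applies to $g$ and $G$.

Suppose $y\ge3$, and put $C=2\cosh y\ge20$. Then
$$\frac{f'^2}{ff''}=\frac{C^2-4}{C^2-\omega C-8}\le\frac{C-2}{C-4}\le\frac98 .$$
Moreover $\sum_{n\ge1} f(ny)\le(e^3-1)^{-1}<0.06$, while $f(0)>1/4$.

Suppose $y\le3$, so that $T\ge6.5$. On $[6.5,\infty)$, since $\beta\le1/2$, we have
$$(\log g)'\le\tfrac12\coth(3.25)-1<-0.49,\qquad(\log g)''\ge-w^{-2}>-0.024 .$$
Hence $0<g'^2\le\frac98gg''$ there. Also $g(w)\le2e^{-w/2}$, so $\sum_{n\ge1} g(nT)<0.09$, while $g(0)=1$. This proves the first claim.

The coefficients $f(ny)$ in (7) are positive. The only real zeros of $\chi$ are therefore double zeros at $T\mathbb Z$, and the integrand in (8) has no other real singularity. The right side of (8) is thus analytic in $T>0$.

So $[x^k]\mathcal M$, a series in $t$ with non-negative coefficients, continues analytically along $(0,t_c)$. By Pringsheim's theorem it converges there to the right side of (8). $\square$

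### 4.2. Proof of Proposition 4.1

Let $T\to\infty$, and put $b=1-\beta$ and $\varepsilon=\frac2\beta e^{-bT/2}$. From (7) and (9),
$$\chi\Big(\frac T2+\frac\zeta b\Big)=x_c\big(1-\varepsilon\cosh\zeta+o(\varepsilon)\big),\qquad 1-\frac t{t_c}\sim\beta\varepsilon^2\log\frac1\varepsilon,\tag{10}$$
locally uniformly in $\zeta\in\mathbb C$.

The function $g$ is even, with $g'<0$ on $(0,\infty)$ and $g''(0)<0$. Its periodisation in (7) converges to $g$ in $C^2[0,7]$. It is strictly convex on $[7,T-7]$ by the preceding proof.

Hence, for large $T$, the function $\chi$ increases on $[0,T/2]$, and its only critical points there are non-degenerate ones at the two ends. It therefore maps a thin cylinder above the real axis conformally onto a neighbourhood of $J=[0,\chi(T/2)]$ with $J$ removed.

Write $\mathcal M=\mathcal M_-+\mathcal M_+$ for the two sums in (1). Summing (8) expresses both as Cauchy integrals. It follows that $\mathcal M_-$ is analytic off $J$, that $\mathcal M_+$ is analytic near $J$, and that
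$$\mathcal M_-(\chi(w))+\mathcal M_+(\chi(w))=\chi(w-i\pi)\tag{11}$$
on the thin cylinder.

On the segment $\zeta\in i(0,3\pi/4]$, the function $\chi(T/2+\zeta/b)$ is real, and by (10) it increases with non-zero derivative. Equation (11) thus continues $\mathcal M_+$ along the real axis beyond $x_c(1+\varepsilon/2)$. By Pringsheim's theorem, $\mathcal M$ converges on the annulus
$$\chi(T/2)<|x|<x_c(1+\varepsilon/2).$$
By analytic continuation, (11) then holds near any compact part of the line $\operatorname{Im}\zeta=\pi/2$, for large $T$.

The point $x_ce^{i\varepsilon\theta}$ corresponds in the limit to the point of this line with $\cosh\zeta=-i\theta$ and $\sinh\zeta=i\sqrt{1+\theta^2}$. The shift $w\mapsto w-i\pi$ is $\zeta\mapsto\zeta-i\varphi$. Therefore, locally uniformly in $\theta$,
$$\mathcal M_t(x_ce^{i\varepsilon\theta})/x_c=1+\varepsilon\big(i\theta\cos\varphi-\sqrt{1+\theta^2}\sin\varphi\big)+o(\varepsilon).$$

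Taking $\theta=0$ gives $\mathcal M_{t_c}(x_c)=x_c$ by monotone convergence. For $m>0$, the value $t=t_\ell$ corresponds to $\varepsilon\sim m/\ell$, which proves (6).

Finally, positivity gives $|\mathcal M_{t_c}-\mathcal M_{t_\ell}|\le x_c-\mathcal M_{t_\ell}(x_c)\sim x_cm\sin\varphi/\ell$ on the circle $|x|=x_c$. Letting $m\to0$ proves (6) for $m=0$. $\square$

## 5. Level lines on the critical disk: proof of Theorem 1.2

We show that beads and Cauchy excursions obey the same branching rule.

### 5.1. Beads

Let $N_\pm$ be a multiple of $\mathsf D_{2+2r_\pm}$, with its sides called arc and chord, of lengths $\tau$ and $L$. Put
$$\psi_\pm(\lambda,\xi)=N_\pm\big(1-e^{-\lambda\tau-\xi L}\big).$$
By scaling and the symmetry between the two sides, we can normalise $N_\pm$ so that
$$\psi_\pm(\lambda,0)=\lambda^{r_\pm},\qquad\psi_\pm(0,\xi)=\xi^{r_\pm}.\tag{12}$$

Let $C_\pm$ be the chain built on $N_\pm$. It is a multiple of $\mathsf D_{2r_\mp}$, and its total lengths have Laplace transform $1/\psi_\pm$. Write $C^x_\pm$ for its law given total chord length $x$.

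Choose $x_1$ according to boundary length, so that the disk is a sample of $\mathsf D_2$ conditioned on its perimeter. By Proposition 2.2, before this conditioning the first beads have law proportional to
$$\int_0^\infty C_+^x\otimes C_-^x\ \frac{dx}x,\tag{13}$$
read counterclockwise from the root.

Apply Proposition 2.2 again inside a bead, with weights $2$ and $2r_\pm$. Under $N_\pm$, the chord length $L$ and the sequence of child beads have joint law
$$c_\pm\,(L+L')^{-2}\,dL\ dC_\mp,\tag{14}$$
where $L'$ is the total chord length of the children. Given these data, the cell is a critical disk of perimeter $L+L'$, rooted at either end of the chord.

Insert $(L+L')^{-2}=\int_0^\infty xe^{-x(L+L')}dx$ into (14). We obtain
$$\psi_\pm(\lambda,\xi)=\lambda^{r_\pm}+c_\pm\int_0^\infty\frac{\xi\,dx}{(x+\xi)\,\psi_\mp(\lambda,x)}.\tag{15}$$
Taking $\lambda=0$ and using (12) shows that $c_+=c_-=\pi^{-1}\sin a$.

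### 5.2. Cauchy excursions

We use the fluctuation theory of [Be, Ch. VI]. The process $X=X^a$ has Lévy measure $\pi^{-1}\sin a\,dx/x^2$. The point $0$ is regular for both half-lines, and $\mathbb P(\pm X_1>0)=r_\pm$.

Let $\widetilde N_-$ be the Itô measure of its excursions above the running infimum, including their final jumps. Let $\widetilde N_+$ be the measure of its excursions below the running supremum, with their increments read in reverse order. In both cases let $\tau$ be the duration and $L$ the absolute value of the total increment.

Define $\widetilde\psi_\pm$ and the chains $\widetilde C_\pm$ as above, viewing a chain as a concatenated path. The $\widetilde\psi_\pm$ are the ladder exponents of $X$. They are homogeneous of degree $r_\pm<1$, so there are no drift terms.

Normalise local times by $\widetilde\psi_\pm(1,0)=1$. Fristedt's formula and Frullani's integral give
$$\log\widetilde\psi_\pm(0,1)=\mathbb E\big[\log|X_1|;\ \pm X_1>0\big].$$
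This vanishes, because the law $\frac{\sin a\,dx}{\pi(x^2-2x\cos a+1)}$ of $X_1$ is invariant under $x\mapsto1/x$. Hence $\widetilde\psi_\pm$ satisfy (12).

Kill $X$ at rate $\lambda$ and split it at its minimum. The two parts are independent, and the first has law proportional to $e^{-\lambda\tau}\widetilde C_-$. By time reversal, the second has law proportional to $e^{-\lambda\tau}\widetilde C_+$. The second part is also an unfinished excursion above the infimum. Comparing total masses, we get
$$\int_0^\infty\mathbb P(X|_{[0,s)}\in\cdot)\,ds=\widetilde C_-\otimes\widetilde C_+,\qquad \int_0^\infty\widetilde N_-(X|_{[0,s)}\in\cdot\,;\ \tau>s)\,ds=\widetilde C_+.\tag{16}$$

Combine the second identity with the compensation formula. On $\{L>0\}$, a path under $\widetilde N_-$ consists of a chain $\widetilde C_+$ of height $L'$ followed by a jump $-(L+L')$, with intensity $\pi^{-1}\sin a\,(L+L')^{-2}dL$.

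Symmetrically, a path under $\widetilde N_+$ consists of a jump $L+L'$ followed by a chain $\widetilde C_-$, with the same intensity. These are path versions of Vigon's *équations amicales* [Vi]. They have exactly the form (14), so $\widetilde\psi_\pm$ satisfy (15).

**Lemma 5.1.** *We have $\psi_\pm=\widetilde\psi_\pm$.*

*Proof.* Fix $\lambda>0$. Let $K$ be the supremum over $\xi\ge0$ of the four ratios $(\psi_\pm/\widetilde\psi_\pm)^{\pm1}$, the signs being chosen independently. Both $\psi_\pm$ and $\widetilde\psi_\pm$ lie between $\xi^{r_\pm}$ and $\lambda^{r_\pm}+\xi^{r_\pm}$, so the ratios tend to $1$ at infinity.

If $K>1$, it is therefore attained at some finite $\xi$. But in (15) the two integrals differ by a factor of at most $K$, and the terms $\lambda^{r_\pm}>0$ coincide. The ratio at $\xi$ is then strictly less than $K$, a contradiction. $\square$

Thus $(\tau,L)$ has the same law under $N_\pm$ and $\widetilde N_\pm$. In particular $L>0$ almost everywhere.

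### 5.3. End of the proof

Disintegrate the first identity of (16) with respect to the final value of the path, and let this value tend to $0$. We test against continuous functionals for which the duration and the depth of the minimum stay in compact subsets of $(0,\infty)$. The left side is continuous by the weak continuity of bridges [CU], and the right side by scaling.

The height of $\widetilde C_\pm$ has density proportional to $x^{r_\pm-1}$. Hence the bridge of $X$, with duration distributed as $ds/s$, has law proportional to $\int\widetilde C^x_-\otimes\widetilde C^x_+\,dx/x$. The cyclic shift exchanges the two factors. So $\mathsf E_a$ is the analogue of (13) for paths, conditioned on total duration $1$.

By Lemma 5.1 and (14), the ordered tree of beads and the ordered tree of sub-excursions, both marked by $(\tau,L)$, now have the same law. Couple them so that they coincide.

The arcs of the children fill the arc of their parent up to a null set, so boundary positions agree with times. A cell of sign $+$ corresponds to the initial jump of its excursion, and a cell of sign $-$ to the final jump. In both cases the size of the jump is the perimeter $L+L'$.

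The path has no other jumps. Any other jump would lie inside an infinite nested sequence of sub-excursions. Their time intervals shrink to a point, because every boundary interval is touched by a cell. Their increments then converge to the jump. These increments alternate in sign, so the jump is zero.

Finally, iterating (14) shows that, given the marked tree, the cells are independent critical disks with their prescribed perimeters. This conditional law depends only on the path. $\square$

By (13), the value of the path at the position of $x_1$ is the quantum length of the level line from $x_1$ to the root.

## 6. The scaling limit

By Proposition 4.1, the weights $p_\ell$ and $d_\ell$ are finite at $t_c$. Boltzmann patches and pockets are therefore well defined.

**Lemma 6.1.** *As $\ell\to\infty$, the coding path of a Boltzmann piece of size $\ell$ converges in law to $\mathsf E_\varphi$ for a patch, and to $\mathsf E_{2\varphi-\pi}$ for a pocket. Here $\mathsf E_0$ is the point mass at $s\mapsto s\mathbf 1_{s<1}$. In both cases $4\beta\ell^{-2}(\log\ell)\,V$ converges in law to $1/\mathcal E$.*

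*Proof.* **Patches.** The numbers $\sigma(k)=x_c^{k-1}[x^k]\mathcal M_{t_c}$ form a probability law with support $\mathbb Z$. By Theorem 1.3, the steps of a Boltzmann patch are $\ell+1$ independent samples of $\sigma$, conditioned to form an excursion. By the cycle lemma, this is a bridge from $0$ to $-1$ shifted at its first minimum.

By (6) with $m=0$, the unconditioned walk, with time and space divided by $\ell$, converges to $X^\varphi$. Moreover $|\widehat\sigma(s)|\le e^{-c|s|}$ on $[-\pi,\pi]$, so the local limit theorem holds and the bridges converge too [Li]. The limiting bridge reaches its minimum at a unique time, and is continuous there. The cyclic shifts therefore converge.

For the volume, positivity and (6) give $|\mathcal M_{t_\ell}(x_ce^{is})|\le x_c(e^{-c|s|}+C/\ell)$. Fourier inversion in (4) and dominated convergence yield
$$\frac{\ell^2p_\ell(t_\ell)}{x_c^{\ell+2}}\longrightarrow\frac1{2\pi}\int_{\mathbb R}e^{i\theta\cos\varphi-\sqrt{\theta^2+m^2}\sin\varphi}\,d\theta=\frac{\sin\varphi}\pi\,mK_1(m),\tag{17}$$
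where $K_1$ is the modified Bessel function and $mK_1(m)=1$ at $m=0$. Hence
$$\mathbb E\big[(t_\ell/t_c)^V\big]=\frac{p_\ell(t_\ell)}{p_\ell(t_c)}\longrightarrow mK_1(m)=\mathbb E\,e^{-m^2/(4\mathcal E)},$$
as required.

**Pockets.** Let $\omega>0$. Given the number $n$ of tips, (5) shows that the step law is $(\delta_1+\omega\sigma)/(1+\omega)$. The key identity is
$$1+\omega e^{i\varphi}=e^{i(2\varphi-\pi)}.$$
It shows that $(x+\omega\mathcal M)/(1+\omega)$ satisfies (6), with $\varphi$ replaced by $2\varphi-\pi$ and the limit divided by $1+\omega$.

Since $(1+\omega)x_c=1-x_c$, Fourier inversion gives $c_n(t_c)\asymp(1-x_c)^n(n+1)^{-2}$. By (5), $n$ follows the negative binomial law $\binom{n+\ell-1}{n}x_c^\ell(1-x_c)^n$, biased by a factor of order $(n+1)^{-2}$. The unbiased law is exponentially concentrated around $(1+\omega)\ell$. Hence $n/\ell\to1+\omega$ in probability.

Conditionally on such an $n$, the argument for patches applies with the angle $2\varphi-\pi$.

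For $\omega=0$ we have $c_n=p_n$, and the same estimate gives $n/\ell\to1$. The only child is a Boltzmann patch of size $n$, and both claims follow. $\square$

*Proof of Theorem 1.1.* Given the types and sizes of its children, the children of a Boltzmann piece are independent Boltzmann pieces, by Section 3. The same branching property holds for cells, by Theorem 1.2 and the Markov property of $h$.

The jumps of the limiting paths have distinct absolute values. Convergence of a coding path therefore implies joint convergence of the ranked sizes, types and positions of the children. In both models the heights are the same function of the types, as the table shows.

Put $A^\ell_u=4\beta\ell^{-2}(\log\ell)V_u^\ell$. If $L^\ell_u/\ell$ has a positive limit, then $\log L_u^\ell/\log\ell\to1$. Lemma 6.1 and induction on $k$ now give the joint convergence of

- the paths of generations less than $k$,
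- the sizes and heights of generations at most $k$,
- the areas $A_u^\ell$ of generation exactly $k$.

In particular, each $A^\ell_u$ converges in law to $A_u$.

It remains to include the areas of earlier generations. Let $(A_u^\infty)$ be a joint subsequential limit. Fatou's lemma gives $A_u^\infty\ge\sum_iA^\infty_{ui}$.

In the continuum $A_u=\sum_iA_{ui}$, since level lines carry no area. By downward induction from generation $k$, both sides of the inequality have the law of $A_u$. They are therefore equal almost surely, which identifies the joint limit. $\square$

## 7. Final remarks

Theorem 1.1 concerns lengths, volumes, heights and the way the level lines are arranged. It does not assert convergence of the uniformised maps or of their graph distances. Nor have we shown that the limiting family of paths determines the conformal structure. It would be natural to combine the present encoding with the methods of [OA1].

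The endpoint $\omega=2$ gives $\varphi=\pi$. The arc loop ensemble then degenerates, and one expects to recover $\mathrm{CLE}_4$.

Finally, [BE2] also attaches a weight $v$ to local minima. For $\omega\in\{0,1\}$ its solution is explicit for every $v$. This suggests looking for a version of Theorem 1.1 with an angle $\varphi$ depending on $v$.

## Appendix A. Proof of Proposition 2.2

We let $\gamma\uparrow2$ in (3), a strategy used for other welding statements in [HP, AHPS, AG2]. For $\gamma<2$, boundary measures are divided by the multiple of $2-\gamma$ that makes them converge locally in probability to the critical measure [APS, §4.1]. This does not affect (3).

We embed each bead in $\mathcal S$ as in (2), so that its vertical average is largest at $0$. Convergence of a chain means joint convergence of the following data: the fields of its ranked beads, as distributions; their boundary measures, weakly; their order; and the total side lengths.

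**Lemma A.1.** *For $W\in(0,4)$, the law $\mathsf D_W^1$ converges as $\gamma\uparrow2$ to its critical counterpart. The length $R$ of the other side has bounded moments of every order $p\in(0,1)$.*

*Proof.* First consider weights $W_\gamma\ge\gamma^2/2$ converging to $W\in[2,4)$. Use the same $\Phi^\dagger$ and $B$ in (2) for all $\gamma$. Fields and boundary measures then converge locally.

By [Re], the normalised chaos on the circle has moments $\Gamma(1-p\gamma^2/4)/\Gamma(1-\gamma^2/4)^p$. Kahane's inequality then shows that the rescaled mass given by $\Phi^\dagger$ to a unit interval has bounded moments of every order $p<1$, negative orders included.

For $p\in(0,1)$, the bound on the three-dimensional Gaussian density gives, uniformly for $\gamma$ near $2$,
$$\mathbb E\sup_{x\in[k,k+1]}e^{-p\gamma|B_{2x}+(\mu x,0,0)|/2}=O(|k|^{-3/2}).$$
By subadditivity, the mass of $\{|\operatorname{Re}z|>K\}$ has $p$th moment $O(K^{-1/2})$. So the boundary measures converge weakly, and both side lengths have bounded moments of all orders less than $1$.

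The law $\mathsf D^1_{W_\gamma}$ is obtained by weighting by one side length to the power $2W_\gamma/\gamma^2-1$, and rescaling. This exponent tends to $W/2-1<1$. Uniform integrability gives the convergence, and Hölder's inequality gives the bound on $R$.

Now let $W<2$. The lengths $L_i$ of the beads on the conditioned side form a Poisson–Dirichlet $(r,r)$ partition in exchangeable order, with $r=1-2W/\gamma^2$. Given these lengths, the beads are independent with laws $\mathsf D^{L_i}_{\gamma^2-W}$. All these laws converge.

For $1-W/2<p<1$, the expectation of $\sum L_i^p$ stays bounded. Subadditivity then bounds $\mathbb ER^p$. Comparison with a slightly smaller $p$ shows that small beads contribute uniformly little to $R$. $\square$

Fix $\rho_L,\rho_R\in(-2,0]$, and let $\eta_\kappa$ be an $\mathrm{SLE}_\kappa(\rho_L;\rho_R)$. The component of its complement that contains a point $z$ is bounded by a piece of the curve and a boundary interval. Let $f_{\kappa,z}$ map $\mathcal S$ conformally onto it, sending $-\infty$ and $+\infty$ to the first and last points of that piece, and a point of the imaginary axis to $z$.

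**Lemma A.2.** *As $\kappa\uparrow4$, the following converge jointly in law for countably many points $z$: the driving function, the maps $f_{\kappa,z}$ (locally uniformly), and the side of the curve on which $z$ lies.*

*Proof.* Work in the half-plane, with Loewner maps $g_t$, driving function $\Lambda$ and force points $V_L\le\Lambda\le V_R$. In the time $\log(V_R-V_L)$, the ratio $(\Lambda-V_L)/(V_R-V_L)$ is a stationary Jacobi diffusion. The triple is recovered from it by integration. Its law is thus continuous in $\kappa$, and we couple the triples so that they converge locally uniformly.

The Loewner maps then converge at any time before $\eta_4$ disconnects $z$. We must show that little happens afterwards.

Let $\theta$, $\theta_L$ and $\theta_R$ be the arguments of $g_t(z)-\Lambda$, $g_t(z)-V_L$ and $g_t(z)-V_R$. Take minus the logarithm of the conformal radius at $z$ as the time $s$. Then $\theta_L$ decreases, and Itô's formula gives
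$$d\theta=\frac{\sqrt\kappa}2\,dB_s-\Big(1-\frac\kappa4\Big)\cot\theta\,ds-\frac{\rho_L}2\,d\theta_L-\frac{\rho_R}2\,d\theta_R,$$
$$d\theta_R=\tfrac12\big(\cot\theta+\cot(\theta_R-\theta)\big)\,ds .$$

By symmetry, suppose that $z$ lies to the right of $\eta_4$. For that curve, $\theta\to0$ and $\theta_R$ increases to a limit in $(0,\pi)$.

Run $\eta_\kappa$ from the first time at which $\theta\le\epsilon$ and $\theta_R\ge2\delta$. While $\theta\le\delta$, the drift of $\theta$ is at most $\frac{|\rho_R|}4(\theta^{-1}+\cot\delta)$. Since $|\rho_R|<2$, there are $p\in(0,1)$, $\theta_0\in(0,\delta)$ and $c>0$, uniform for $\kappa$ near $4$, such that
$$\theta^p+c\int\theta^{p-2}\,ds$$
is a supermartingale until $\theta$ reaches $\theta_0$.

So $\theta$ reaches $\theta_0$ with probability at most $(\epsilon/\theta_0)^p$, and the stopped integral has mean $O(\epsilon^p)$. With probability tending to $1$ as $\epsilon\to0$, uniformly in $\kappa$, the point $z$ therefore ends on the right. On the same event, the remaining time $s$ and the remaining variation of $\theta_R$ are small.

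The first bound shows that the Riemann map normalised at $z$ changes little. On the unit circle, the image of $V_R$ moves at the bounded speed $|\cot(\theta_R-\theta)|$. The second marked point ends at angle $2\theta_R$ from it. Hence the marked domains converge. $\square$

*Proof of Proposition 2.2.* By scaling, (3) is equivalent to the following statement. Cutting $\mathsf D^1_{W_1+W_2}$, normalised on its left side, gives the law $\mathsf D^1_{W_1}\otimes\mathsf D^1_{W_2}$ weighted by $R^{2(W_1+W_2)/\gamma^2-1}$ and rescaled by $1/R$. Here $R$ is the outer length of the left surface.

The exponent has a limit in $[0,1)$. By Lemma A.1, this law converges to its critical counterpart.

Take $\kappa=\gamma^2$ and use Skorokhod's representation along a subsequence. We may assume that the following converge almost surely: the field and boundary measure $(\Phi_\gamma,\nu_\gamma)$, the data of Lemma A.2 for rational $z$, and the two lists of beads.

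The limiting field $\Phi$ and curve $\eta$ are independent, and the limiting lists have the desired law. It remains to check that they are the lists cut out by $\eta$.

Let $z$ lie in a component of the complement of $\eta$, with boundary interval $I$. By Schwarz reflection, $f_{\kappa,z}$ converges locally uniformly up to the side of $\mathcal S$ that $f_{4,z}$ sends to $I$. The pull-back of $\nu_\gamma$ therefore gives a mass bounded away from zero to a fixed interval of that side.

In particular, the bead containing $z$ has bounded rank, which we may take constant along a further subsequence. Its embedding by $f_{\kappa,z}$ is a horizontal translate of its standard embedding. The translations are bounded, since the boundary measures of the standard embeddings are tight.

Passing to the limit in the change of coordinates shows that the component containing $z$, as a quantum surface, is the corresponding bead of the limiting list. Its outer length is $\nu(I)$.

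If two points lead to the same bead, their maps $f_{\kappa,z}$ differ by bounded translations, so the points lie in the same limiting component. A diagonal extraction thus gives an injection from components to beads, preserving side and order.

The intervals $I$ carry all of $\nu$, because $\eta$ meets the boundary in an independent Lebesgue-null set. The outer lengths of the limiting beads also sum to $\nu(\partial\mathcal S)$. The injection is therefore a bijection. $\square$
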